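# Smash-nilpotent cycles on products and on abelian varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

A numerically trivial cycle need not be zero, but Voevodsky has conjectured that it is always nilpotent: some external power $z\times\cdots\times z$ should be rationally equivalent to zero ([Vv], Conj. 4.2). Such a cycle is called *smash-nilpotent*. Abelian varieties provide a natural test. The rational Chow group of a polarized abelian variety $A$ is a direct sum of irreducible representations of $\mathbf{SL}_2$, each contained in one of the Beauville components $CH_s(A)$ ([B1], [B2]). Those with $s\neq 0$ consist of numerically trivial cycles. We prove that such a representation consists of smash-nilpotent cycles as soon as it contains a nonzero cycle of dimension $\le 2$. It follows that $CH^p_s(A)$ is smash-nilpotent for all $s>0$ when $p\le 4$ or $\dim A\le 7$.

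This comes from a statement about arbitrary varieties. Let $\Gamma^n(X,o)$ be the $n$-th modified diagonal of a pointed variety, in the sense of Gross–Schoen and O'Grady (5.1), and put
$$\nu(d)=d\quad\text{for } d\le 2,\qquad\qquad \nu(d)=d+\tfrac12(d-1)\,d!\quad\text{for } d\ge 3 .$$

**Theorem.** *Let $X$ be a smooth projective connected variety of dimension $d$ over an algebraically closed field. Then $\Gamma^n(X,o)$ is smash-nilpotent for $n>2\nu(d)$. In particular $\Gamma^5(S,o)$ is smash-nilpotent for every surface $S$.*

The bound for surfaces is optimal, and the motive of $X$ is not assumed to be finite-dimensional. The theorem amounts to a "theorem of the cube" for cycles of any dimension: a $d$-cycle on a product of varieties is smash-nilpotent as soon as its projections to the products of at most $2\nu(d)$ factors are.

The case $d=1$ is known. After Voevodsky and Voisin had treated algebraically trivial cycles ([Vv], [V1]), Kahn and Sebastian proved that $CH_s(A)$ is smash-nilpotent for $s$ odd [KS], and Sebastian settled the case of 1-cycles on abelian varieties [Se1]. Ouriachi and Kahn derived the latter from a theorem of the cube for 1-cycles [Ka]. To our knowledge, the results available for cycles of higher dimension on a general abelian variety were formal consequences of these (see the introduction of [Se2]). Voisin has shown that $\Gamma^n(X,o)=0$ for $n\ge (d+1)(\gamma+1)$ if $X$ is swept out by curves of genus $\gamma$ through $o$ [V3]. This bound depends on $X$, and no bound depending only on $d$ holds modulo algebraic equivalence, even for curves [V2].

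Our proof borrows Voisin's use of sweeping curves, and the idea of Colombo–van Geemen and Herbaut that linear systems produce relations between cycles ([CG], [H]). The new step is to pass curves through a large number $r$ of general points at once, and to use the fact that their genus grows only linearly in $r$, at a rate depending only on $d$.

We do not prove Voevodsky's conjecture for all 2-cycles on abelian varieties: the numerically trivial part of $CH^2_0(A)$, which is conjectured to vanish, remains. For $d\ge3$ our bound is larger than the expected one, $n>2d$.

Section 1 reduces smash-nilpotence to the vanishing of symmetric and alternating powers. Section 2 introduces an algebra in which symmetric powers are conveniently computed. We bound the length of products in this algebra in section 3, and obtain the sharp bound for surfaces in section 4. The main theorem is proved in section 5. Section 6 contains the applications to abelian varieties, and a proof of Voevodsky's conjecture for 2-cycles on Fermat hypersurfaces of dimension $\ge 5$.

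## 1. Symmetric and alternating powers

**(1.1)** We work over an algebraically closed field $k$ of any characteristic. A *variety* is smooth, projective and connected. Chow groups have rational coefficients. We use [F] freely, in particular the localization sequence and the surjectivity of push-forward by a proper surjective morphism. By [dJ], every integral projective scheme is the image of a variety under a generically finite morphism.

If a finite group $G$ acts on a $\mathbf Q$-vector space $V$, we write $V_G$ for the space of coinvariants. A vector vanishes in $V_G$ if and only if its average under $G$ is zero.

**(1.2)** A class $z\in CH(X)$ is smash-nilpotent if $z^{\times N}=0$ in $CH(X^N)$ for some $N$. These classes form a subspace, which is preserved by correspondences and contains the algebraically trivial classes ([Vv], Cor. 3.2; [V1]).

**(1.3)** Let $e_N^+$ and $e_N^-$ be the idempotents of $\mathbf Q[\mathfrak S_N]$ attached to the trivial and sign characters. Let $X_1,\dots,X_n$ be varieties and $z\in CH(X_1\times\cdots\times X_n)$. The group $(\mathfrak S_N)^n$ acts on $CH(X_1^N\times\cdots\times X_n^N)$, and $z^{\times N}$ is fixed by the diagonal subgroup. For $0\le j\le n$ and $\varepsilon\in\{+,-\}^j$ we put
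$$z_N^{\varepsilon}=(e_N^{\varepsilon_1}\otimes\cdots\otimes e_N^{\varepsilon_j}\otimes1\otimes\cdots\otimes 1)\,z^{\times N}.$$
If $z_N^\varepsilon=0$, then $z_M^\varepsilon=0$ for all $M\ge N$, because $e_M^\pm=e_M^\pm e_N^\pm$.

The following criterion is an instance of a principle due to Snowden: radicals in twisted commutative algebras are detected on super vector spaces [Sn]. We give a direct proof.

**Proposition 1.4.–** *Assume that for each $\varepsilon\in\{+,-\}^n$ we have $z_N^\varepsilon=0$ for $N\gg0$. Then $z$ is smash-nilpotent.*

*Proof*: We show by descending induction on $j$ that $z^\varepsilon_N=0$ for $\varepsilon\in\{+,-\}^j$ and $N\gg 0$. The case $j=0$ is the assertion.

Suppose that $z_N^{(\varepsilon,+)}=z_N^{(\varepsilon,-)}=0$, and put $M=N^2$. Let $\mathbf Q[\mathfrak S_M]$ act through the factor $X_{j+1}^M$, and let $I$ be the annihilator of $z_M^\varepsilon$. This left ideal is stable under conjugation, since $z_M^\varepsilon$ is fixed by the diagonal subgroup. It is therefore two-sided. It contains $e_N^+$ and $e_N^-$, because $e_N^\pm z_M^\varepsilon$ is obtained by applying $e_M^{\varepsilon_1}\otimes\cdots\otimes e_M^{\varepsilon_j}$ to $z_N^{(\varepsilon,\pm)}\times z^{\times(M-N)}$.

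A Young diagram with $N^2$ boxes has a row or a column of length $\ge N$. By the branching rule, no irreducible representation of $\mathfrak S_M$ is killed by both $e_N^+$ and $e_N^-$. Hence $I=\mathbf Q[\mathfrak S_M]$ and $z_M^\varepsilon=0$. ∎

## 2. The algebra $R(X)$

**(2.1)** We fix a finite disjoint union of varieties $T$, which will be specified in section 5. For a variety $X$ we put
$$\widetilde R(X)=\bigoplus_{a\ge0}CH(X\times T^a)_{\mathfrak S_a}.$$
Correspondences from $X$ to $Y$ act on these spaces. The external product of cycles gives a compatible associative product $\widetilde R(X)\otimes\widetilde R(Y)\to\widetilde R(X\times Y)$. Because we have taken coinvariants, $x\times y$ and $y\times x$ correspond under the exchange of $X$ and $Y$. In particular *$x^{\times N}\in\widetilde R(X^N)$ is invariant under $\mathfrak S_N$.* Restriction to the diagonal makes $\widetilde R(X)$ a commutative $CH(X)$-algebra.

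**(2.2)** We call $x\in\widetilde R(X)$ *negligible* if $x^{\times N}=0$ for some $N$. A sum of negligible elements is negligible, since $(x+y)^{\times N}$ is a sum of permutations of the elements $x^{\times a}\times y^{\times (N-a)}$. Negligible elements are also stable under correspondences, and under external product with arbitrary elements.

Let $R(X)$ be the quotient of $\widetilde R(X)$ by the negligible elements. It is a commutative $CH(X)$-algebra. We have pull-backs, push-forwards and external products, satisfying the projection and base change formulas.

The ring $\Lambda:=R(\operatorname{Spec}k)$ is the quotient of $\widetilde R(\operatorname{Spec}k)$ by its nilradical. Thus $\Lambda$ is *reduced*, and it contains $\mathbf Q$. We write $\int_X:R(X)\to\Lambda$ for the push-forward, and $x(o)\in\Lambda$ for the restriction of $x$ to a point $o\in X$. For $\alpha\in CH(Y\times X)$ and $x\in R(X)$ we put $\alpha^*x=p_{Y*}(\alpha\cdot p_X^*x)$.

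**Lemma 2.3.–** *Let $\alpha\in CH^1(Y\times X)$, and let $\alpha'\in CH^1(Y)$ and $\alpha''\in CH^1(X)$ be its restrictions to $Y\times\{o\}$ and $\{o'\}\times X$. For $x\in R(X)$ we have*
$$\alpha^*x=\Big(\int_Xx\Big)\,\alpha'+\Big(\int_X\alpha''x\Big)\cdot 1 .$$

*Proof*: We may assume that $\alpha$ is the class of a line bundle. Let $B$ be the abelian variety $\mathrm{Pic}^0(X)_{\rm red}$, and $\wp\in CH^1(B\times X)$ the class of the Poincaré bundle, normalized along $B\times\{o\}$. Then $\alpha=p_Y^*\alpha'+p_X^*\alpha''+(f\times1)^*\wp$ for some morphism $f:Y\to B$. It suffices to prove that $u=\wp^*x$ is negligible for each $x\in\widetilde R(X)$.

Since $(2_B\times1)^*\wp=2\wp$, we have $2_B^*u=2u$. So $u$ is fixed by the Deninger–Murre projector $\pi_1$ which defines the motive $h^1(B)$ [DM]. By (2.1), $u^{\times N}$ is then fixed by the correspondence $e_N^+\circ\pi_1^{\times N}$ of $B^N$. This correspondence is zero for $N>2\dim B$ ([Ku], Thm. 3.3.1). ∎

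**(2.4)** Let $C$ be a smooth projective connected curve. Applying the lemma to the diagonal of $C$, we find
$$x=x(o)\cdot 1+\Big(\int_Cx\Big)[o]\qquad\text{for all }x\in R(C).$$
In particular $x(o)$ does not depend on $o$. The same then holds on any variety $X$, since two points of $X$ lie on the image of a curve. We denote by $R^+(X)$ the ideal of elements $x$ with $x(o)=0$. It is preserved by pull-back.

The formula also shows that the product of two elements of $R^+(C)$ is zero. Restricting to points and to normalizations of curves, we get, for a surface $S$ and $x\in R^+(S)$:
$$\int_Sz\,x=0\ \ \text{ for } z\in CH^2(S),\qquad\qquad\int_SD\,x^a=0\ \ \text{ for } D\in CH^1(S),\ a\ge2 .\tag{2.4.a}$$

## 3. Curves through many points

**(3.1)** We will use the following standard remark. Let $V\to B$ be a morphism of schemes of finite type over a field, and $G$ a finite group acting on $V$ over $B$. *If $CH_i(V_b)_G=0$ for all $i<a$ and all geometric points $b$ of $B$, then $CH_i(V)_G=0$ for $i<a$.*

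Indeed, by localization and noetherian induction, it suffices to see that $\varinjlim_U CH_i(V_U)_G=0$ when $B$ is integral and $U$ runs over its dense open subsets. This limit is $CH_{i-\dim B}(V_\eta)_G$, where $\eta$ is the generic point. It injects into the corresponding group for the geometric generic fiber.

By the *total genus* of a projective curve we mean the sum of the genera of the normalizations of its reduced irreducible components.

**Lemma 3.2.–** *Let $C$ be a connected projective curve of total genus $\gamma$ over an algebraically closed field, and $o\in C$. Then $CH_i\big((C\smallsetminus o)^N\big)_{\mathfrak S_N}=0$ for $i<N-\gamma$.*

*Proof*: The group in question is $CH_i(\mathrm{Sym}^N(C\smallsetminus o))$ ([F], Ex. 1.7.6). Let $C_1,\dots,C_q$ be the normalizations of the components of $C$. Since $C$ is connected, we can number them and choose points $o_l\in C_l$ so that $o_1$ maps to $o$, and each $o_l$ with $l\ge2$ maps to the image of a point of some $C_{l'}$ with $l'<l$.

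For $\mathbf n=(n_1,\dots,n_q)$ with $\sum n_l=N$, put $V_{\mathbf n}=\prod\mathrm{Sym}^{n_l}C_l$. The finite maps $V_{\mathbf n}\to \mathrm{Sym}^NC$ are jointly surjective. We prove by induction on $\sum l\,n_l$ that $CH_i(V_{\mathbf n})$ has image zero in $CH_i(\mathrm{Sym}^N(C\smallsetminus o))$.

The nonempty geometric fibers of the Abel–Jacobi map
$$\prod\mathrm{Sym}^{n_l}(C_l\smallsetminus o_l)\longrightarrow\prod\mathrm{Pic}^{n_l}(C_l)$$
are affine spaces, of dimension $\ge N-\gamma$ by Riemann–Roch. By (3.1) the source has no $CH_i$. Hence $CH_i(V_{\mathbf n})$ is generated by subvarieties along which, for some $l$, the $l$-th divisor contains $o_l$.

If $l=1$, such a subvariety maps outside $\mathrm{Sym}^N(C\smallsetminus o)$. If $l\ge2$, we replace $o_l$ by a point of $C_{l'}$ with the same image in $C$. This gives a subvariety of some $V_{\mathbf n'}$ with the same image in $\mathrm{Sym}^NC$, and the induction hypothesis applies to $\mathbf n'$. ∎

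**(3.3)** Let $X\subset\mathbf P$ be a nondegenerate variety of dimension $d\geq1$, and $c\le d$. A general linear subspace $\Pi$ of codimension $c$ is transverse to $X$ and is spanned by $X\cap\Pi$. This follows by induction on $c$ from Bertini's theorem and the vanishing of $H^0(\mathcal I_X(1))$ and $H^1(\mathcal I_X)$.

Put $t=\dim\Pi+1$, and consider the $t$-tuples of points of $X$ which span a subspace of codimension $c$ transverse to $X$. They form an open subset of $X^t$, which is nonempty by the above, hence dense.

**Lemma 3.4.–** *Let $X$ be a variety of dimension $d\ge1$, and $\lambda>\frac12(d-1)\,d!$. There exist an integer $r\ge1$, a point $o\in X$, a birational morphism $(f_1,\dots,f_r):B\to X^r$ with $B$ integral and projective, and a closed subscheme $\mathcal C\subset B\times X$, such that:*

(i) *$\mathcal C$ contains $B\times\{o\}$ and the graphs of $f_1,\dots,f_r$;*

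(ii) *the geometric fibers of $\mathcal C\to B$ are connected curves of total genus $<\lambda r$.*

*Proof*: If $d=1$, take $B=X^r$ and $\mathcal C=B\times X$ with $r$ large. Assume $d\ge2$. Embed $X$ by the complete linear system of a very ample line bundle $L$, and put $r=h^0(L)-d$. By (3.3), $r+1$ general points of $X$ span a $\mathbf P^r$ which cuts out a smooth connected curve. Its genus $\gamma$ is given by $2\gamma-2=(K_X+(d-1)L)\cdot L^{d-1}$. When $L$ runs over the powers of a fixed ample line bundle, we have
$$\gamma\sim\tfrac12(d-1)L^d\qquad\text{and}\qquad r\sim L^d/d!\ .$$
So we can choose $L$ with $r\geq 1$ and $\gamma<\lambda r$.

Fix the first of the $r+1$ points to be a general point $o$. We get a rational map from $X^r$ to the Hilbert scheme of $X$. Let $B$ be the closure of its graph and $\mathcal C$ the corresponding flat family. Condition (i) is clear.

Every geometric fiber of $\mathcal C$ is a specialization of the generic fiber over a discrete valuation ring. After a finite extension of this ring, the family is dominated by an iterated blow-up at closed points of a regular semistable model. The special fiber of that blow-up is connected and has total genus $\le\gamma$. The same therefore holds for its image, which proves (ii). ∎

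**Proposition 3.5.–** *Let $X$ be a variety of dimension $d\ge1$, and $x\in R^+(X)$. Then $\int_Xx^m=0$ for $m>d+\frac12(d-1)\,d!$.*

*Proof*: Apply Lemma 3.4 with $\lambda=m-d$, and put $N=mr$. Let $W$ be the $N$-fold fiber product of $\mathcal C$ over $B$, and $q:W\to X^N$ the projection. Let $W^\circ\subset W$ be the open subset where no coordinate equals $o$. The fibers of $\mathcal C$ have total genus $<N-dr$. So (3.1) and Lemma 3.2 give
$$CH_{dr}(W^\circ)_{\mathfrak S_N}=0 .$$

Consider the linear map
$$\phi:CH_{dr}(W)\to\Lambda,\qquad \phi(\zeta)=\int_{X^N}q_*\zeta\cdot x^{\times N}.$$
It is $\mathfrak S_N$-invariant by (2.1). It vanishes on cycles supported outside $W^\circ$, because $x(o)=0$. Hence $\phi=0$.

Now take for $\zeta$ the section of $W\to B$ in which each $f_i$ is repeated $m$ times. Then $q_*\zeta$ is the $r$-th external power of the small diagonal of $X^m$, so $\phi(\zeta)=(\int_Xx^m)^r$. Since $\Lambda$ is reduced, the result follows. ∎

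## 4. The case of surfaces

For a surface, Proposition 3.5 applies when $m\ge4$. To reach $m=3$ we replace curves by pencils of curves, and use the argument of Bloch and Srinivas [BS].

**Lemma 4.1.–** *Let $S$ be a surface. There exist positive integers $n<3r$, a variety $P$ of dimension $2r$, morphisms $f_1,\dots,f_n:P\to S$, a class $\xi\in CH^2(P)$, and finitely many classes $\eta_l\in CH^1(P)$ and $D_l\in CH^1(S)$, such that $\deg\xi^r>0$ and*
$$\sum_{i=1}^nf_i^*x=\Big(\int_Sx\Big)\,\xi+\sum_l\Big(\int_SD_l\,x\Big)\,\eta_l\qquad\text{for all }x\in R^+(S).\tag{4.1.a}$$

*Proof*: Let $L$ be a very ample line bundle, $n=L^2$ and $r=h^0(L)-2$. For large powers of a fixed ample bundle we have $r\sim n/2$, so we can assume $n<3r$. Embed $S$ in $\mathbf P^{r+1}$ by $|L|$. By (3.3), $r$ general points of $S$ span a subspace of codimension 2, which meets $S$ transversally in $n$ points.

These $n$ points are rational over a finite extension of the function field of $S^r$. By (1.1) there is a variety $P$ of dimension $2r$ on which they define morphisms $f_1,\dots,f_n:P\to S$, with $(f_1,\dots,f_r):P\to S^r$ surjective. Denote by $[f_i]\in CH^2(P\times S)$ the class of the graph of $f_i$. The class
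$$Z=\sum_i\,[f_i]-p_S^*(L\cdot L)$$
vanishes on the generic fiber of $P\times S\to P$. It is therefore supported over a divisor of $P$. Using (1.1) again, we can write
$$Z=\sum_l(j_l\times1)_*\alpha_l ,$$
where the $j_l:Y_l\to P$ are morphisms from varieties of dimension $2r-1$, and $\alpha_l\in CH^1(Y_l\times S)$.

Let $x\in R^+(S)$. By (2.4.a) we have $Z^*x=\sum_i f_i^*x$. On the other hand $Z^*x=\sum_l j_{l*}\alpha_l^*x$. Lemma 2.3 now gives (4.1.a), with $\xi=\sum_l j_{l*}\alpha_l'$, $\eta_l=j_{l*}1$ and $D_l=\alpha_l''$.

Finally apply (4.1.a) to the class $[o]$ of a point, which lies in $R^+(S)$. We get $\xi=\sum_i f_i^*[o]$ in $R(P)$. So $\deg\xi^r$ is the sum of the degrees of all the maps $(f_{i_1},\dots,f_{i_r}):P\to S^r$. These degrees are $\ge0$, and at least one is positive. ∎

**Proposition 4.2.–** *Let $S$ be a surface and $x\in R^+(S)$. Then $\int_Sx^3=0$.*

*Proof*: Put $\mu_a=\int_Sx^a$. We know that $\mu_a=0$ for $a\ge4$ (Prop. 3.5). With the notation of the lemma, put $x_i=f_i^*x\in R(P)$. Applying (4.1.a) to the powers of $x$ and using (2.4.a), we obtain
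$$\sum_ix_i=\mu_1\xi+\eta,\qquad\qquad\sum_ix_i^a=\mu_a\,\xi\quad\text{for }a\ge2,$$
where $\eta$ is a $\Lambda$-linear combination of divisor classes on $P$. Newton's identities give, in $R(P)[[t]]$,
$$\prod_{i=1}^n(1+tx_i)=\exp\big(t\eta+F(t)\,\xi\big),\qquad\text{with }\ F(t)=\mu_1t-\frac{\mu_2}2\,t^2+\frac{\mu_3}3\,t^3 .$$
We integrate over $P$. Only the terms of codimension $2r$ contribute, so that
$$\int_P\prod_{i=1}^n(1+tx_i)=\sum_{b=0}^r\frac{t^{2r-2b}\,F(t)^b}{(2r-2b)!\;b!}\int_P\eta^{2r-2b}\,\xi^b .$$

The left-hand side has degree $\le n<3r$ in $t$. On the right, the term of index $b$ has degree $\le 2r+b$. Only $b=r$ contributes to the coefficient of $t^{3r}$, and we find
$$\frac{\deg\xi^r}{r!}\Big(\frac{\mu_3}3\Big)^r=0 .$$
Since $\deg\xi^r\ne0$ and $\Lambda$ is reduced, $\mu_3=0$. ∎

Combining Propositions 3.5 and 4.2 and polarizing, we get:

**Corollary 4.3.–** *Let $X$ be a variety of dimension $d\geq 1$, and $x_1,\dots,x_m\in R^+(X)$ with $m>\nu(d)$. Then $\int_Xx_1\cdots x_m=0$.* ∎

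## 5. Modified diagonals and the theorem of the cube

**(5.1)** Let $X_1,\dots,X_n$ be varieties with base points $o_1,\dots,o_n$. For $I\subset\{1,\dots,n\}$, let $\rho_I$ be the endomorphism of $\prod X_i$ which replaces the coordinates of index $i\notin I$ by $o_i$. For $z\in CH(\prod X_i)$ we put
$$z^{\rm red}=\sum_I(-1)^{n-|I|}\rho_{I*}z .$$
The *modified diagonal* $\Gamma^n(X,o)\in CH_d(X^n)$ is the cycle $z^{\rm red}$ obtained from the small diagonal $z$ of $X^n$, with all base points equal to $o$ ([GS], [OG]). Put $\pi=[\Delta_X]-[X\times o]$, and number the factors of $X\times X^n$ from $0$ to $n$. Then $\Gamma^n(X,o)$ is the push-forward to $X^n$ of $\prod_{i=1}^np_{0i}^*\pi$.

**Theorem 5.2.–** *Let $X$ be a variety of dimension $d$. The cycle $\Gamma^n(X,o)$ is smash-nilpotent for $n>2\nu(d)$.*

*Proof*: The case $d=0$ is trivial. We apply Proposition 1.4 to $z=\Gamma^n(X,o)$. Let $\varepsilon\in\{+,-\}^n$.

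Suppose first that the number of minus signs is odd. The diagonal transposition then acts on $z_2^\varepsilon$ both by $1$ and by $-1$, so $z_2^\varepsilon=0$.

Suppose now that this number is even. Group the factors carrying a minus sign in pairs, and leave the others alone. This writes $X^n=T_1\times\cdots\times T_m$, where each $T_i$ is $X$ or $X^2$, and $m\ge n/2>\nu(d)$. We apply sections 2 to 4 with $T=T_1\sqcup\cdots\sqcup T_m$. For this choice,
$$\widetilde R(\operatorname{Spec}k)=\bigoplus_{a_1,\dots,a_m}CH(T_1^{a_1}\times\cdots\times T_m^{a_m})_{\mathfrak S_{a_1}\times\cdots\times\mathfrak S_{a_m}} .$$

Define $x_i\in CH(X\times T_i)\subset\widetilde R(X)$ by $x_i=\pi$ if $T_i=X$, and $x_i=p_{01}^*\pi\cdot p_{02}^*\pi$ if $T_i=X^2$. These classes vanish on $\{o\}\times T_i$, so they define elements of $R^+(X)$. By (5.1), $\int_Xx_1\cdots x_m$ is the class of $z$. Corollary 4.3 therefore says that $z$ is nilpotent in $\widetilde R(\operatorname{Spec}k)$. In other words, for $N\gg0$, the average of $z^{\times N}$ under the group $(\mathfrak S_N)^m$ acting on $T_1^N\times\cdots\times T_m^N$ is zero.

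When $T_i=X^2$, the $i$-th copy of $\mathfrak S_N$ acts diagonally on $X^N\times X^N$, and $(e_N^-\otimes e_N^-)(\sigma\otimes\sigma)=e_N^-\otimes e_N^-$ for all $\sigma\in\mathfrak S_N$. So the operator $e_N^{\varepsilon_1}\otimes\cdots\otimes e_N^{\varepsilon_n}$ factors through the above average, and $z_N^\varepsilon=0$. ∎

**Theorem 5.3.–** *Let $X_1,\dots,X_n$ be pointed varieties, and $z\in CH_d(X_1\times\cdots\times X_n)$. If $n>2\nu(d)$, the cycle $z^{\rm red}$ is smash-nilpotent.*

*Proof*: By (1.1) we may assume that $z=(h_1,\dots,h_n)_*[Y]$, where $Y$ is a variety of dimension $d$ and the $h_i:Y\to X_i$ are morphisms. Choose $o\in Y$. A change of base points modifies $z^{\rm red}$ by an algebraically trivial cycle, so by (1.2) we may take $o_i=h_i(o)$. Then $z^{\rm red}=(h_1\times\cdots\times h_n)_*\Gamma^n(Y,o)$, and Theorem 5.2 applies. ∎

**Corollary 5.4.–** *A $d$-cycle on a product of varieties is smash-nilpotent if and only if its projections to the products of at most $2\nu(d)$ factors are. In particular, Voevodsky's conjecture holds for 2-cycles on a product if it holds for 2-cycles on each product of at most four of the factors.*

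*Proof*: If $n>2\nu(d)$, the theorem expresses $z$, up to a smash-nilpotent cycle, in terms of its projections to products of fewer factors. We conclude by induction on $n$, noting that projections preserve numerical triviality. ∎

*Remark* 5.5.– Let $S$ be a surface with $b_1=0$ whose motive is finite-dimensional. Then $e_N^-$ is zero as a correspondence of $S^N$ for $N\gg0$ [Ki]. Only $\varepsilon=(+,+,+)$ remains to be considered in Proposition 1.4, and the proof of Theorem 5.2 shows that $\Gamma^3(S,o)$ is smash-nilpotent. This is a weak form of the relation $\Gamma^3=0$ found by Beauville and Voisin for K3 surfaces [BV].

## 6. Application to abelian varieties

**(6.1)** Let $A$ be an abelian variety of dimension $g$, with a symmetric ample class $\theta$. Recall from [B1] that $CH^p(A)$ is the direct sum of the subspaces $CH_s^p(A)$, on which $n_A^*$ acts by $n^{2p-s}$ and $n_{A*}$ by $n^{2(g-p)+s}$. Moreover $CH_s^p(A)=0$ if $s<0$ and $p\le1$.

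The group $\mathbf{SL}_2$ acts on $CH(A)$ through correspondences, and its Weyl element acts by the Fourier transform
$$\mathcal F:CH_s^p(A)\xrightarrow{\ \sim\ }CH_s^{g-p+s}(A).$$
The space $CH(A)$ is a direct sum of irreducible subrepresentations with bases $(z,\theta z,\dots,\theta^{g+s-2q}z)$, where $z\in CH_s^q(A)$ is primitive ([B2], Thm. 4.2 and Prop. 5.2). By (1.2), the smash-nilpotent cycles form a subrepresentation. An irreducible subrepresentation therefore consists of smash-nilpotent cycles as soon as it contains a nonzero one.

**Theorem 6.2.–** *Let $z\in CH_s^p(A)$ and $d=\min(g-p,\,p-s)$. The cycle $z$ is smash-nilpotent in each of the following cases:*

a) *$d\le2$ and $s\ne0$;*

b) *$d\ge3$ and $s>(d-1)\,d!$.*

*Proof*: The cycle $\mathcal Fz$ has dimension $p-s$. Replacing $z$ by $\mathcal Fz$ if necessary, we may assume that $z$ has dimension $d\ge0$. If $d\le2$ and $s<0$, then $\mathcal Fz$ lies in $CH_s^{d+s}(A)$, which is zero. In the remaining cases $s>0$, and $n:=2d+s$ is greater than $2\nu(d)$.

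We use the relation between modified diagonals and Beauville components found in [MY] and [V3]. Let $\delta:A\to A^n$ be the diagonal and $\sigma:A^n\to A$ the sum, and take $0$ as base point. The map $\sigma\circ\rho_I\circ\delta$ is multiplication by $|I|$. Hence
$$\sigma_*\big((\delta_*z)^{\rm red}\big)=\sum_{i=0}^n(-1)^{n-i}\binom ni\,i^n\,z=n!\,z .$$
The left-hand side is smash-nilpotent by Theorem 5.3. ∎

Applied to $z=[A]$ and $n=2g$, the same formula shows that $\Gamma^{2g}(A,0)$ is not numerically trivial. So Theorem 5.2 is optimal for $d\le2$.

**Corollary 6.3.–** *If $p\le4$ or $g\le7$, every element of $CH_s^p(A)$ with $s>0$ is smash-nilpotent.*

*Proof*: The case $s=1$ is proved in [KS], Prop. 1. If $s\ge2$, we have $p-s\le2$ under the first hypothesis, and $(g-p)+(p-s)\le5$ under the second. In both cases $d\le2$. ∎

**Corollary 6.4.–** *Voevodsky's conjecture holds for 2-cycles on $A$ if and only if the numerically trivial elements of $CH_0^2(A)$ are smash-nilpotent. It holds for 2-cycles on all abelian varieties if it holds for 2-cycles on all products of four curves.*

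*Proof*: The first assertion follows from Theorem 6.2 a), since $\mathcal F$ exchanges $CH_0^{g-2}(A)$ and $CH_0^2(A)$. For the second, choose a generically finite surjective morphism $h$ from a product of curves to $A$. If $z$ is a numerically trivial 2-cycle on $A$, apply Corollary 5.4 to $h^*z$, and use $h_*h^*z=(\deg h)\,z$. ∎

**(6.5)** When cohomology in degree 4 is algebraic, the component $s=0$ can be eliminated. Let us say that a variety is *of abelian type* if its Chow motive is a direct summand of a finite sum $\bigoplus h(A_i)$, where the $A_i$ are abelian varieties; no Tate twist is allowed. The class of such summands is stable under tensor product, and contains the motives of curves and the Lefschetz motive ([Ka]). We use $\ell$-adic cohomology, with $\ell$ invertible in $k$.

**Proposition 6.6.–** *Let $X$ be a variety of abelian type, of dimension $n$. Assume that $H^4(X)$ and $H^{2n-4}(X)$ are spanned by algebraic classes. Then every numerically trivial 2-cycle on $X$ is smash-nilpotent.*

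*Proof*: There are correspondences $\alpha_i$ from $X$ to $A_i$ and $\beta_i$ from $A_i$ to $X$, preserving the dimension of cycles, with $\sum\beta_i\circ\alpha_i=[\Delta_X]$. Let $\varpi_i$ be the Deninger–Murre projector of $A_i$ onto homology of degree 4. On 2-cycles it is the projection onto the component $s=0$. Put $u=\sum\beta_i\circ\varpi_i\circ\alpha_i$. By Theorem 6.2 a), $z-u_*z$ is smash-nilpotent for every 2-cycle $z$ on $X$.

In cohomology $u$ acts as the projector onto $H^{2n-4}(X)$. By hypothesis it is therefore homologous to a correspondence $v=\sum a_l\times b_l$, with $a_l\in CH^2(X)$ and $b_l\in CH_2(X)$.

If $z$ is numerically trivial, then $v_*z=0$. So $z$ is congruent to $(u-v)_*z$ modulo smash-nilpotent cycles, and hence to $(u-v)^N_*z$ for every $N$. The motive of $X$ is finite-dimensional and $u-v$ is homologically trivial. Thus $(u-v)^N=0$ for $N\gg0$ ([Ki], Prop. 7.5). ∎

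**Corollary 6.7.–** *Voevodsky's conjecture holds for 2-cycles on a smooth Fermat hypersurface of dimension $n\ge5$.*

*Proof*: Let $F^n$ be the Fermat hypersurface of dimension $n$ and of the given degree. By [SK], it is the image of the blow-up of $F^{n-1}\times F^1$ along $F^{n-2}\times F^0$. By induction and the blow-up formula, it is of abelian type. The condition on cohomology follows from the Lefschetz hyperplane theorem. ∎

For $n$ odd the corollary already follows from finite-dimensionality; the new cases are the even $n\ge6$.

**(6.8)** The cycle $\Gamma^n(X,o)$ is homologically trivial for $n>2d$. Voevodsky's conjecture therefore predicts that Theorem 5.2 holds with $\nu(d)=d$ in every dimension. By the proof of Theorem 6.2, this would make $CH_s(A)$ smash-nilpotent for all $s>0$, and it would follow from Corollary 4.3 with $m=d+1$. The factor $d!$ in our bound is the asymptotic ratio $L^d/h^0(L)$ for a very ample line bundle $L$, and we do not know how to remove it. The first case left open is that of $\Gamma^7$ for threefolds.
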